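\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}
\title{Uniformly Rotating Vortex Patches without an Axis of Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2-D incompressible Euler equation has simply connected uniformly rotating vortex patches with no axis of symmetry. For every sufficiently large $m$, there are infinitely many such patches with analytic boundary, and infinitely many with exactly $m$ corners of 90 degrees, whose symmetry group is the cyclic group of order $m$. They accumulate at a symmetric patch with $3m$ corners, which we show to be nondegenerate. The proof uses no computer assistance.
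\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem formulation and main results}
We study the 2-D incompressible Euler equation
\[
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=-\nabla^\perp\phi,\qquad \phi=-\tfrac1{2\pi}\log|\cdot|*\omega\qquad\text{in }\R^2.
\]
A bounded simply connected domain $D$ is a \emph{V-state} with angular velocity $a$ if the solution with initial datum $\one_D$ rotates rigidly about the origin at the rate $a$. For a Lipschitz domain, this means that the stream function of the co-rotating frame,
\[
\phi_\dag(\xi)=-\frac1{2\pi}\int_D\log|\xi-\xi'|\,d\xi'+\frac a2|\xi|^2,
\]
is constant on $\partial D$. All our patches have the form $D(f)=\{re^{i\theta}:0\le r<f(\theta)\}$ with $f$ positive and Lipschitz.

Huang, Tong and Zheng \cite{HTZ} recently constructed, for each $m\ge12$, an $m$-fold V-state with $m$ corners of 90 degrees. They left its uniqueness open. Their patches are mirror symmetric, and so, to our knowledge, is every simply connected V-state constructed so far. We show that mirror symmetry is not forced by the equation, and that the order of symmetry and the number of corners are far from determining a V-state.

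\begin{thm}[V-states without an axis of symmetry]\label{thm:main}
There is $m_0$ such that the following holds for every integer $m\ge m_0$.
\begin{enumerate}[(i)]
\item There are infinitely many pairwise non-similar V-states $D(f)$ with real-analytic boundary whose only symmetries are the $m$ rotations by multiples of $2\pi/m$.
\item There are infinitely many pairwise non-similar V-states $D(f)$ with the same symmetry group whose boundary is analytic except at exactly $m$ points. At each of these points, two $C^1$ arcs meet at an interior angle of $90$ degrees.
\end{enumerate}
In both cases $f$ can be taken arbitrarily close, in the uniform norm, to the function $f_{3m}$ of Theorem \ref{thm:corner}.
\end{thm}

The proof requires a patch with corners whose linearization is nondegenerate. The next theorem provides one. It also gives a local answer to the uniqueness question.

\begin{thm}[Nondegenerate V-states with 90-degree corners]\label{thm:corner}
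For every sufficiently large integer $k$ there is a V-state $D(f_k)$ such that $f_k$ is even and $\frac{2\pi}k$-periodic, $f_k\in C^1([0,\frac\pi k])$, $f_k(0)=1$, $f_k'(0^+)=-1$, and $f_k'<0$ in $(0,\frac\pi k)$. It has the following properties.
\begin{enumerate}[(i)]
\item It is nondegenerate in the sense of Definition \ref{def:nd}.
\item If $D(f)$ is a $k$-fold V-state, $\nabla\phi_\dag$ vanishes somewhere on $\partial D(f)$, and $\|f-f_k\|_{L^\infty}$ is small enough, then $D(f)$ is a rotated and dilated copy of $D(f_k)$.
\item We have $f_k(\theta)=\exp(-\eta_{-2/k}(k\theta)/k)$, where $\nu\mapsto\eta_\nu\in C^1([0,\pi])$ is analytic on an interval $(-\nu_0,0)$ and continuous on $(-\nu_0,0]$.
\end{enumerate}
\end{thm}

\begin{rmk}
The thresholds for $m$ and $k$ come from an analyticity argument and are not explicit. We do not obtain patches with trivial symmetry group. The function $f_k$ belongs to the monotone class used in \cite{HTZ}, but global uniqueness in that class remains open. In particular, we do not claim that $f_k$ is the solution found there.
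\end{rmk}

\subsection{Historical background}
Deem and Zabusky \cite{DZ} computed $m$-fold V-states near the disk. They were constructed by Burbea \cite{Bur} and by Hmidi, Mateu and Verdera \cite{HMV}, and continued globally by Hassainia, Masmoudi and Wheeler \cite{HMW}. Further branches bifurcate from the Kirchhoff ellipses \cite{CCG,HM}, and a non-convex example was obtained with computer assistance in \cite{CLG}. All these constructions impose a reflection symmetry. We refer to \cite{Hmi} for a recent account. Configurations of several separate patches are more flexible; see the computations of Luzzatto-Fegiz and Williamson \cite{LW} and the desingularization of point vortex equilibria in \cite{HW}.

Patches with right angles were computed by Wu, Overman and Zabusky \cite{WOZ}, and their existence was proved in \cite{HTZ}. Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of a Lipschitz V-state are right angles. For the related Sadovskii patch, del Pino, Musso and Wei \cite{DMW} proved nondegeneracy with computer assistance.

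There is a close analogy with gravity water waves. Longuet-Higgins and Fox \cite{LF} found that almost-highest waves depend on the crest in an oscillatory way. Plotnikov \cite{Plo} and Buffoni, Dancer and Toland \cite{BDT} proved that the Morse index diverges near the highest wave, and deduced secondary bifurcations. Zufiria \cite{Zuf} computed non-symmetric waves with several unequal crests per period. The patches of Theorem \ref{thm:main} are of this last kind.

\subsection{Key ideas in the proof}
As in \cite{HTZ}, we use logarithmic polar coordinates. The number $k$ of crests then enters only through a parameter $\nu=-2/k$, which can be given any real value.
\begin{enumerate}
\item We write symmetric solutions with corners as fixed points of a compact analytic map, and we bound all monotone fixed points in the \emph{unphysical} range $\nu\ge0$. The comparison argument and the height estimate adapt ideas of \cite{HTZ}.
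\item As $\nu\to+\infty$, the linearization tends to an operator with constant coefficients, so all monotone fixed points are nondegenerate. By degree theory, their number is odd. Analytic continuation in the manner of Dancer \cite{Dan} and Buffoni--Toland \cite{BT} carries a curve of nondegenerate fixed points across $\nu=0$. This curve meets $\nu=-2/k$ for every large $k$.
\item Near such a solution we allow three different crests per period. Each crest faces a saddle point, at which the stream function has a value $-s_j\le0$. The crest is a corner exactly when $s_j=0$. Nondegeneracy lets us prescribe $(s_1,s_2,s_3)$ freely, at the cost of a forcing term with three parameters.
\item The difference between a forced solution and a mirror image of it solves a linear equation with a positive potential. The Morse index of this equation diverges as the two exchanged crests sharpen. Whenever an eigenvalue crosses zero, one component of the forcing must vanish. The Poincar\'e--Miranda theorem yields crossings for two different mirrors simultaneously, with $s_1>s_2>s_3$. A conservation law removes the last component.
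\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:reform} sets up the fixed-point problem. Section \ref{sec:est} contains the a priori estimates, and Section \ref{sec:exist} produces nondegenerate fixed points. Section \ref{sec:near} describes the nearby forced solutions and proves Theorem \ref{thm:corner}. Theorem \ref{thm:main} is proved in Section \ref{sec:break}. We write $f\asymp g$ if $cg\le f\le Cg$ for positive constants $c$ and $C$.

\section{Reformulation of the Problem}\label{sec:reform}

\subsection{Logarithmic polar coordinates}
Let $\T=\R/6\pi\Z$ and $\CC=\T\times\R$, with points $z=x+iy=(x,y)$. For $\nu\in\R$, put $S(y)=(e^{\nu y}-1)/\nu$, where $S(y)=y$ if $\nu=0$. Define
\[
G(z)=-\frac1{2\pi}\log|1-e^{iz/3}|,\qquad G_1(z)=\sum_{j=1}^3G(z+2\pi j)=-\frac1{2\pi}\log|1-e^{iz}|.
\]
These are fundamental solutions of $-\Delta$ with periods $6\pi$ and $2\pi$. For $\eta\in C(\T)$ with graph $\Gamma$, let
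\[
\psi_\eta(z)=\int_{\min(y,0)}^0(y'-y)\,dS(y')-\int_\T\int_0^{\eta(x')}G(z-z')\,dS(y')\,dx'.
\]
Then $\Delta\psi_\eta=e^{\nu y}\one_{\{y<\eta\}}$, and $\psi_\eta\in C^1_{loc}$ depends continuously on $\eta$. We call
\begin{equation}\label{eq:profile}
\psi=\lambda S(y)+c_0+\psi_\eta\qquad(\lambda,c_0\in\R)
\end{equation}
a \emph{profile} if $\psi=0$ on $\Gamma$. Profiles are preserved by reflections in $x$ and by the translations $\psi\mapsto e^{-\nu y_1}\psi(x+x_1,y+y_1)$.

Suppose that $\nu=-2/k$, that $\eta$ is Lipschitz, and that $f(\theta)=e^{-\eta(k\theta)/k}$ is $2\pi$-periodic. Set $x=k\theta$ and $y=-k\log r$, so that $r^2=e^{\nu y}$. With $2a=1+\lambda\nu$, the function $\psi/k^2$ has planar Laplacian $2a-\one_{D(f)}$. It is bounded at the origin and equals $ar^2/2+O(\log r)$ at infinity. Hence $\psi=k^2\phi_\dag+\mathrm{const}$, and profiles correspond exactly to V-states $D(f)$. Near a boundary point where $\nabla\psi\neq0$, the boundary is analytic. This follows from \cite[Theorem 3.1$'$]{KNS}; the hypotheses are verified in the proof of \cite[Theorem 1.1]{HTZ}.

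We will use signed measures $\sigma=\sigma_x\,dx$ supported in a bounded part of $\CC$, where the slice $\sigma_x$ lives on the vertical line through $x$ and has total variation $|\sigma_x|$. For $0<\gamma<1$ and $r\le1$,
\begin{equation}\label{eq:kernel}
|\sigma_x|\le|x-x_0|^{\gamma-1}\ \text{ for all }x\quad\Longrightarrow\quad\osc_{B_r(z_0)}G*\sigma\le C_\gamma r^\gamma .
\end{equation}
Indeed, for $z\in B_r(z_0)$, the difference $|G(z-z')-G(z_0-z')|$ is at most $Cr/|x'-x_0|$ if $|x'-x_0|\ge2r$. Otherwise it is at most $C+|\log(|x'-x|/r)|+|\log(|x'-x_0|/r)|$.

\subsection{Even curves}
Let $\eta\ge0$ be even and $2\pi$-periodic. Put $w=S(\eta)$ and $\Omega=\{|x|<\pi,\ 0<y<\eta(x)\}$. For $y\ge0$ define
\[
\Psi(z)=\iint_\Omega\big[G_1(z-z')-G_1(-z')\big]\,dS(y')\,dx',\qquad\lambda=\Psi_y(0),\qquad\psi=\lambda S-\Psi.
\]
This $\psi$ has the form \eqref{eq:profile}, with $\psi(0)=0$ and $\nabla\psi(0)=0$. We have $4\pi\partial_yG_1=1-P$, where $P(z)=\sinh y/(\cosh y-\cos x)$ and $\int_{-\pi}^\pi|P|\,dx=2\pi$. Therefore
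\begin{equation}\label{eq:Psiy}
\lambda=\frac1{4\pi}\iint_\Omega(1+P)\,dS\,dx,\qquad|\Psi_y|\le\max w,\qquad\Psi_y\ge-\tfrac12S(y).
\end{equation}
Set $U=\psi_y-\nu\psi$ and $H=-\psi_x$. With $z'=(x',\eta(x'))$, integration by parts gives
\begin{align}
U(z)&=\int_{-\pi}^\pi\big[G_1(z-z')-G_1(-z')\big]e^{\nu\eta(x')}\,dx',\label{eq:U}\\
H(z)&=\int_{-\pi}^\pi G_1(z-z')\,dw(x')=\frac1{4\pi}\int_0^\pi\log\Big(1+\frac{2\sin x\sin x'}{\cosh(y-y')-\cos(x-x')}\Big)dw(x').\label{eq:H}
\end{align}
Along $\Gamma$ we have
\begin{equation}\label{eq:along}
\frac d{dx}\big[e^{-\nu\eta}\psi(x,\eta)\big]=e^{-\nu\eta}(\eta'U-H).
\end{equation}

\begin{lem}\label{lem:exp}
Suppose that either $\eta$ is continuous and nondecreasing on $[0,\pi]$ with $\eta(0)=0$, or $\eta$ is Lipschitz with $\eta(x)\asymp\delta+x$ on $[0,\pi]$ for some $\delta\ge0$. Let $B$ be the supremum plus the total variation of $e^{\nu\eta}$. For $z=(x,\eta(x))$ with $0\le x\le\pi$ and $r=|z|$, there is $\Lambda\ge0$ such that
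\begin{equation}\label{eq:exp}
U=\Lambda\eta+O(Br),\qquad H=\Lambda x+O(Br).
\end{equation}
In the first case the constants depend only on $\max\eta$. If $\eta\asymp\delta+x$, then $\Lambda\asymp\log(1/r)$ for small $r$.
\end{lem}

\begin{proof}
We may assume that $r$ is small. Choose $x_r$ so that $|z'|\le Cr$ for $|x'|\le x_r$ and $|z'|\ge2r$ for $|x'|\ge x_r$. Both $U$ and $H$ are integrals of $G_1(z-z')-G_1(-z')$, against $e^{\nu y'}dx'$ and $e^{\nu y'}dy'$ respectively. The length of $\Gamma$ in any disk is at most $C$ times the radius, so the part $|x'|\le x_r$ contributes $O(Br)$. On the rest, the kernel equals
\[
\frac{xx'+yy'}{2\pi|z'|^2}+O\Big(\frac{r^2}{|z'|^2}+r\Big),
\]
and the error again contributes $O(Br)$. By evenness, the main terms of $U$ and $H$ are
\[
\frac y\pi\int_{x'>x_r}e^{\nu y'}\frac{y'\,dx'}{|z'|^2}=:\Lambda y\qquad\text{and}\qquad\frac x\pi\int_{x'>x_r}e^{\nu y'}\frac{x'\,dy'}{|z'|^2}.
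\]
The two integrals differ by $\int e^{\nu y'}d\arctan(y'/x')=O(B)$. The last claim follows from the formula for $\Lambda$.
\end{proof}

\subsection{The fixed-point problem}
We introduce two auxiliary parameters. The parameter $\delta\in[0,1]$ rounds off the corner. The parameter $t\in[0,1]$ will serve to compute a degree. Put $\Psi^0=1-e^{-y}\cos x$, and
\begin{gather*}
\Psi^t=t\Psi+(1-t)\Psi^0,\qquad\lambda^t=t\lambda+1-t,\\
U^t=tU+(1-t)(1-e^{-y}\cos x),\qquad H^t=tH+(1-t)e^{-y}\sin x.
\end{gather*}
Let $X=\{g\in C([0,\pi]):g(0)=0\}$ and $\varrho=(\delta^2+x^2)^{1/2}$. Given $g\in X$, define an even $2\pi$-periodic function $\eta\ge0$ and a function $\mathbf T(g)$ by
\[
\eta(x)^2=\varrho(x)^2+2\int_0^xg\varrho\,dx',\qquad\mathbf T(g)=\frac1\varrho\Big(\frac{\eta H^t}{U^t}-x\Big),\qquad\mathbf T(g)(0)=0.
\]
Here $U^t$ and $H^t$ are evaluated on $\Gamma$. Let $\CO$ be the set of $(g,\nu,\delta,t)$ for which the expression for $\eta^2$ and the function $U^t$ are positive wherever $\varrho>0$. Since $\eta\eta'=x+g\varrho$, the equation $g=\mathbf T(g)$ says that $\eta'U^t=H^t$.

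\begin{lem}\label{lem:T}
The set $\CO$ is open, and $\mathbf T:\CO\to X$ is continuous and locally compact. For $\delta=0$, it is real-analytic in $(g,\nu)$.
\end{lem}

\begin{proof}
Locally uniformly in the parameters, $\eta$ is Lipschitz and $\eta\asymp\varrho$. For small $\varrho$, Lemma \ref{lem:exp} gives $U^t\asymp\varrho\,(1+t\log(1/\varrho))$ and $\eta H^t-xU^t=O(t\varrho^2+\varrho^3)$. Hence
\begin{equation}\label{eq:Tsmall}
|\mathbf T(g)|\le C/\log(1/\varrho)\qquad\text{for small }\varrho.
\end{equation}
The functions $U$ and $H$ are logarithmic potentials of bounded densities. They are therefore equicontinuous on $\Gamma$ and continuous in the parameters. Together with \eqref{eq:Tsmall}, this proves the first statement.

Let $\delta=0$, and let $(g,\nu)$ be complex and close to a real point. Then $\operatorname{Im}\eta'$ is uniformly small. Write $4\pi G_1(x,y)=y-\log(2\cosh y-2\cos x)$. At $(x-x',\eta(x)-\eta(x'))$, the argument of the logarithm has real part and modulus comparable to $1-\cos(x-x')$. Thus $U$ and $H$ are holomorphic in $(g,\nu)$ for each $x$. The proof of Lemma \ref{lem:exp} applies with $|z'|^2$ replaced by $x'^2+y'^2$ and with $x_r$ a large multiple of $x$. It gives $|\Lambda|\asymp\log(1/x)$. So \eqref{eq:Tsmall} persists, and $\mathbf T$ is locally bounded and holomorphic.
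\end{proof}

A \emph{monotone fixed point} is a fixed point with $\delta=0$ and $\eta'\ge0$ on $[0,\pi]$. By \eqref{eq:H}, it has $\eta'>0$ in $(0,\pi)$. It also has $\eta'(0^+)=1$, because $g(0)=0$. When $t=1$, it gives a profile, by \eqref{eq:along}.

\subsection{Nondegeneracy}
Let $d(x)=\operatorname{dist}(x,2\pi\Z)$. Let $E$ be the space of $u\in C(\T)$ with $u=o(d^{1/2})$ as $d\to0$, normed by $\sup|u|/d^{1/2}$. Let $\hat E\cong E\oplus\R^3$ be obtained by adding three smooth cutoff functions, one at each corner. For a monotone fixed point with $t=1$, put $W=e^{-\nu\eta}U|_\Gamma$ and
\[
\mathcal Ku(x)=\int_\T G\big(x-x',\eta(x)-\eta(x')\big)\frac{u(x')}{W(x')}\,dx',\qquad\CL(u,\alpha,\beta)=u-\mathcal Ku-\alpha-\beta w.
\]
The operator $\CL$ is the linearization of the profile equation, with $u=U\dot\eta$ for a variation $\dot\eta$ of the curve.

By \eqref{eq:kernel}, the part of $\mathcal K$ coming from $\{d\le\rho\}$ has norm at most
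\begin{equation}\label{eq:tail}
C\sup_{d\le\rho}d/W,
\end{equation}
where $C$ depends only on $\sup\eta/d$. This tends to zero with $\rho$, since $W\asymp d\log(1/d)$ near the corners. The remaining part maps the unit ball to an equicontinuous family that is uniformly Lipschitz at the corners. So $\mathcal K:E\to\hat E$ is compact, and $\CL:E\times\R^2\to\hat E$ is Fredholm of index $-1$. These bounds also hold for complex $(g,\nu)$, so $\CL$ depends analytically on $(g,\nu)$. By \eqref{eq:U} and \eqref{eq:H}, the functions $u=U$ and $u=H$ give elements of the kernel. They correspond to dilating and rotating the patch.

\begin{defn}\label{def:nd}
The fixed point is \emph{nondegenerate} if $\dim\ker\CL=2$.
\end{defn}

Note that this condition concerns all perturbations of period $6\pi$, with no parity assumption.

\begin{lem}\label{lem:inv}
At a nondegenerate fixed point, $I-D_g\mathbf T$ is invertible.
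\end{lem}

\begin{proof}
It suffices to prove injectivity. An element of the kernel induces an even variation $\dot\eta=O(d)$. By \eqref{eq:along}, the variation of $\psi(x,\eta(x))$ vanishes. This says that $u=U\dot\eta\in E$ satisfies $\CL(u,\alpha,\beta)=0$ for suitable $\alpha,\beta$. Hence $u\in\operatorname{span}(U,H)$, that is, $\dot\eta=c_1+c_2\eta'$. Letting $x\to0^\pm$ gives $c_1\pm c_2=0$.
\end{proof}

\section{Estimates for Monotone Fixed Points}\label{sec:est}

In this section, $\eta$ is a monotone fixed point, and either $t=1$ and $\nu\ge0$, or $t\in[0,1]$ and $\nu=0$. In both cases,
\begin{equation}\label{eq:level}
\Psi^t=\lambda^tS\quad\text{and}\quad U^t=\lambda^te^{\nu y}-\Psi^t_y\qquad\text{on }\Gamma.
\end{equation}
Put $h=\eta(\pi)$ and $A=S(h)\ge h$. The first lemma replaces the monotonicity of $\Psi/y$, which was proved in \cite{HTZ} for $\nu\le0$.

\begin{lem}\label{lem:comp}
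Let $b=S'/S$. If $\Psi^t(x,0)\ge\kappa(1-\cos x)$ with $\kappa\ge0$, then $U^t\ge\kappa(b\Psi^0-\Psi^0_y)$ on $\Gamma\cap\{y>0\}$.
\end{lem}

\begin{proof}
In $\{y>0\}$, the function $\Phi=\Psi^t-\kappa\Psi^0$ is bounded and satisfies $-\Delta\Phi=\chi:=te^{\nu y}\one_{\{y<\eta\}}$. Hence $\Phi\ge0$. We have $b\ge\nu$, $b'=\nu b-b^2<0$ and $\chi_y\le\nu\chi$. So $Z=b\Phi-\Phi_y$ satisfies
\[
(-\Delta-2b')Z=b\chi-\chi_y-\nu b'\Phi\ge0,\qquad\text{while}\qquad(-\Delta-2b')b=-\nu b'\ge0.
\]
For $\eps>0$, the function $Z+\eps b$ is positive near $y=0$ and has nonnegative lower limit as $y\to\infty$. The maximum principle gives $Z\ge0$. Finally, $b\Psi^t-\Psi^t_y=U^t$ on $\Gamma$ by \eqref{eq:level}.
\end{proof}

\begin{prop}\label{prop:apriori}
With absolute constants, we have $A\le C$, $\lambda^t\ge c$, and on $(0,\pi]$
\begin{equation}\label{eq:bounds}
U^t\ge c\Big((1+\nu)\eta+\frac{x^2}\eta\Big),\qquad H^t\ge c\sin x,\qquad\frac{cx}{1+\nu}\le\eta\le Cx.
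\end{equation}
If $t=1$, then $W\ge c\min(1,\sqrt\nu\,d)$. Every sequence of monotone fixed points with $\nu\to\infty$ has a subsequence along which $h\to0$, $w\to c_*(1-\cos x)$ uniformly for some $c_*>0$, and $W\to\frac12$ locally uniformly in $\{d>0\}$.
\end{prop}

\begin{proof}
\emph{Step 1: $h\le C$.} Suppose that $h>2$, and let $z=(\pi,h)$. Then \eqref{eq:level} gives $\lambda A\le\Psi(z)$, because $A>\Psi^0(z)$. For $z'\in\Omega$,
\begin{equation}\label{eq:trough}
G_1(z-z')-G_1(-z')=\frac1{2\pi}\log\frac{|e^{iz'}-1|}{|e^{iz'}-e^{iz}|}\le\frac{K(y')}{2\pi},\qquad K(y)=y+\log\frac2{1-e^{y-h}}.
\end{equation}
Let $\ell(y)$ be the length of the horizontal slice of $\Omega$. Since $P\ge\tanh(y/2)$, we obtain
\[
\int_0^h\big[A(1+\tanh\tfrac y2)-2K(y)\big]\ell(y)\,dS(y)\le0.
\]
As $\ell$ is nonincreasing, the same inequality holds with $\ell$ replaced by $\one_{(0,h')}$ for some $h'\in(0,h]$. Note that $K$ is increasing. If $h'\le h/4$, then $h\le A\le2K(h/4)\le h/2+C$. If $h'>h/4$ and $h$ is large, then the $dS$-average of $\tanh(y/2)$ over $(0,h')$ is at least $\frac12$. Using $y\le S(y)$ and $S'\le(1+\nu)A$, we get
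\[
\frac32A\le\frac2A\int_0^hK\,dS\le A+C(1+\nu).
\]
Since $A\ge h+\nu h^2/2\ge(1+\nu)h$, both cases give $h\le C$.

\emph{Step 2: $\lambda^t\ge c$.} We may assume that $t\ge\frac12$. By \eqref{eq:Psiy}, $\int w\,dx\le C\lambda^t$. By monotonicity, $w\le C\lambda^t$ on $J=[\frac\pi3,\frac{2\pi}3]$. Hence \eqref{eq:Psiy} and \eqref{eq:level} give
\[
e^{-\nu\eta}U^t\le\lambda^t+\tfrac12w+1-t\le C\lambda^t\qquad\text{on }J.
\]
On the other hand, $e^{-\nu\eta}U^tw'=H^t\ge c\int_Jw'>0$ on $J$, by \eqref{eq:H} and Step 1. Integrating over $J$ proves the claim.

\emph{Step 3: $A\le C$.} If $t<1$, then $A=h$. Let $t=1$ and $A\ge2$. In \eqref{eq:trough}, use $|e^{iz'}-e^{iz}|\ge c(\pi-|x'|)$, and split the integral at $\pi-|x'|=A^{-2}$. This gives $\lambda A\le C\lambda\log A+C$, and Step 2 applies.

\emph{Step 4: the limit $\nu\to\infty$.} We have $h=\nu^{-1}\log(1+\nu A)\to0$. So \eqref{eq:level} gives, uniformly in $x$,
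\[
\lambda w(x)=\int_{-\pi}^\pi\big[G_1(x-x',0)-G_1(x',0)\big]w(x')\,dx'+o(1).
\]
These integrals are equicontinuous, and $c\le\lambda\le A\le C$. Along a subsequence, $\lambda$ converges and $w$ converges uniformly. The limit of $w$ is monotone and nonconstant on $[0,\pi]$, so its first cosine coefficient is nonzero. Convolution with $G_1(\cdot,0)$ multiplies $\cos jx$ by $1/(2j)$. Hence $\lambda\to\frac12$ and $w\to c_*(1-\cos x)$. It follows that $W=\lambda-\Psi_y/(1+\nu w)\to\frac12$ away from the corners.

\emph{Step 5: lower bounds for $U^t$ and $H^t$.} We claim that $1-t+t\int_0^\pi\sin x\,dw\ge c$. If not, take a sequence along which this quantity tends to zero. Then $t\to1$, and $\nu$ stays bounded by Step 4. Along a subsequence, $\eta$ tends to a constant $h_0$ in $(0,\pi)$, and $\Psi^t$ converges in $C^1$ to a function $\Psi_\infty(y)$. Step 2 shows that $h_0>0$. Since $\Psi_\infty(0)=0$ and $\Psi_\infty$ is strictly concave on $(0,h_0)$, we have $\Psi_\infty(h_0)<\Psi_\infty'(0)S(h_0)$. This contradicts \eqref{eq:level}.

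By the claim and \eqref{eq:H}, $H^t\ge c\sin x$ on $[0,\pi]\times[0,h]$. In particular, $\Psi^t(x,0)\ge c(1-\cos x)$. Now $b\ge1/y+\nu/2$, and
\[
b\Psi^0-\Psi_y^0=b(1-e^{-y})-e^{-y}+(1+b)e^{-y}(1-\cos x).
\]
So Lemma \ref{lem:comp} yields the bound for $U^t$. For $t=1$, it follows that $W\ge ce^{-\nu\eta}\sqrt\nu\,d$. We also have $W\ge\lambda-Ae^{-\nu\eta}$. These two inequalities give the bound for $W$.

\emph{Step 6: bounds for $\eta$.} The expansion \eqref{eq:exp} holds for $U^t$ and $H^t$, with $\Lambda$ replaced by $t\Lambda+1-t$ and $B\le C(1+\nu)$. Where $\eta\ge x$, it gives $H^t\le U^t+C(1+\nu)\eta\le CU^t$, so $\eta'\le C$. Where $\eta\le x\le\pi/2$, it gives $U^t\le H^t+C(1+\nu)x\le C(1+\nu)H^t$, so $\eta'\ge c/(1+\nu)$. The bounds for $\eta$ follow.
\end{proof}

\begin{cor}\label{cor:compact}
For each $\nu_1$, the monotone fixed points considered in this section with $\nu\le\nu_1$ form a compact subset of $\CO$. Moreover, for all parameter values, monotonicity is an open condition among fixed points with $\delta=0$.
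\end{cor}

\begin{proof}
By \eqref{eq:bounds}, the estimate \eqref{eq:Tsmall} holds uniformly. Away from $x=0$, the function $U^t$ is bounded below, $\eta$ is uniformly Lipschitz, and $U^t$ and $H^t$ are equicontinuous. So the functions $g=\mathbf T(g)$ are equicontinuous. Their limits lie in $\CO$ by \eqref{eq:bounds}.

Fix a small $\eps>0$. A fixed point close to a monotone one has $\eta'>0$ on $(0,\pi-\eps]$. If $M$ is the maximum of the negative part of $\eta'$ on $[0,\pi]$, then \eqref{eq:H} and $\eta'U^t=H^t$ give $M\le C\eps\log(1/\eps)M$. Hence $M=0$.
\end{proof}

\section{Existence of Nondegenerate Fixed Points}\label{sec:exist}

\begin{lem}\label{lem:large}
If $t=1$ and $\nu$ is large, then all monotone fixed points are nondegenerate, and their number is odd.
\end{lem}

\begin{proof}
Take a sequence with $\nu\to\infty$ as in Proposition \ref{prop:apriori}, and a bounded sequence $(u,\alpha,\beta)\in\ker\CL$. By \eqref{eq:kernel}, $\lambda w=\Psi|_\Gamma\le Cd^{3/4}$, so $w$ converges in $E$. The quantity \eqref{eq:tail} is at most $C(\rho+\nu^{-1/2})$. On $\{d\ge\rho\}$, we have $1/W\to2$, and the curves flatten uniformly. As in the proof that $\mathcal K$ is compact, it follows that a subsequence of $(u,\alpha,\beta)$ converges in $E\times\R^2$. Its limit solves
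\[
u-2G(\cdot,0)*u=\alpha+\beta c_*(1-\cos x)\qquad\text{on }\T.
\]
The operator on the left multiplies $e^{ijx}$ by $1-1/|j|$ for $j\in\frac13\Z\setminus\{0\}$. Hence $\beta=0$ and $u\in\operatorname{span}(1,\cos x,\sin x)$. Since $u(0)=0$, the limit lies in a fixed space of dimension two. By Riesz's lemma, $\dim\ker\CL\le2$ for large $\nu$.

By Lemma \ref{lem:T} and Corollary \ref{cor:compact}, the total Leray--Schauder index of the monotone fixed points is well defined. It does not change as we first decrease $\nu$ to $0$ and then decrease $t$ to $0$. At $t=\nu=0$, the equation reads $\eta=\Psi^0(x,\eta)$. It has exactly one positive solution, because $\Psi^0/y$ decreases strictly from $\infty$ to $0$ when $0<x\le\pi$. Since $y-\Psi^0=\frac12(y^2-x^2)+O(|z|^3)$, this solution comes from some $g\in X$. The linearized equation is $(U^0\dot\eta)'=0$ with $\dot\eta(0)=0$, so $\dot\eta=0$ and the index is $\pm1$. For large $\nu$, each monotone fixed point has index $\pm1$ by Lemma \ref{lem:inv}. So their number is odd.
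\end{proof}

\begin{prop}\label{prop:nd}
There is $\nu_0>0$ and a family $\eta_\nu$, $-\nu_0<\nu<0$, of nondegenerate monotone fixed points with $t=1$. The corresponding $g\in X$ is analytic in $\nu$ and converges as $\nu\to0$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of monotone fixed points $(g,\nu)$ with $t=1$ and $\nu\in\R$. Let $\Sigma^\circ$ be the subset of nondegenerate ones. Near a point of $\Sigma^\circ$, the set $\Sigma$ is an analytic graph over $\nu$, and the same is true after complexification.

Near any $p\in\Sigma$, Lyapunov--Schmidt reduction identifies $\Sigma$ with a real-analytic set in finite dimensions. The condition $\dim\ker\CL\ge3$ defines an analytic subset. Each irreducible component of the complexified germ that is not contained in this subset is a curve, and it meets the subset only at $p$. The real points of such a curve either reduce to $p$ or form an arc through $p$ with an injective analytic Puiseux parametrization; see \cite[Chapters 7 and 9]{BT}. Thus, near $p$, the set $\overline{\Sigma^\circ}\setminus\{p\}$ consists of an \emph{even} number of half-arcs. Each lies in $\Sigma^\circ$, and $\nu$ is strictly monotone along it.

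Fix $\nu_1$ as in Lemma \ref{lem:large}. By Corollary \ref{cor:compact}, the set $\overline{\Sigma^\circ}\cap\{0\le\nu\le\nu_1\}$ is a finite graph. It has an odd number of vertices on $\{\nu=\nu_1\}$, each of degree one. The vertices with $0<\nu<\nu_1$ have even degree. So some vertex on $\{\nu=0\}$ has odd degree, and one of the half-arcs at that vertex enters $\{\nu<0\}$.
\end{proof}

\section{Solutions near a Nondegenerate Fixed Point}\label{sec:near}

From now on, fix $\nu\in(-\nu_0,0)$. Write $\eta_*$, $\Gamma_*$, $\psi_*$, $w_*$, $W_*$, $U_*$ and $H_*$ for the objects associated with $\eta_\nu$. Constants may depend on them. The corners are $p_j=(2\pi j,0)$ for $j=1,2,3$. The reflection $\iota_j(x,y)=(4\pi j-x,y)$ fixes $p_j$ and exchanges the other two corners. These reflections generate a dihedral group of order six, which commutes with $\CL$.

\subsection{The forced problem}
Since $G(z)-G(-z)=y/6\pi$ and $H_*=W_*w_*'$, the functional $v\mapsto\int_\T v\,dw_*$ annihilates the range of $\CL$. Choose a smooth, odd, $2\pi$-periodic function $F_0$ that vanishes near the corners and has $\int F_0\,dw_*\ne0$.

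Next, restrict $I-\mathcal K$ to odd functions whose three translates by multiples of $2\pi$ add up to zero. The restriction has index $-1$, because such a function has one free corner value. Smooth functions that are constant near each corner are dense in $\hat E$. So we can choose one, $F_1$, in this symmetry class and outside the range.

Extend $F_0$ and $F_1$ to $\CC$ by multiplying them by a cutoff in $y$ that equals one near $[0,\max\eta_*]$. Let $\CF$ be the three-dimensional space spanned by $F_0$ and the translates of $F_1$. It is the sum of two inequivalent irreducible representations, and neither of them lies in the range of $\CL$. Since the range is invariant,
\begin{equation}\label{eq:range}
\text{no nonzero element of $\CF$ has its trace on $\Gamma_*$ in the range of $\CL$.}
\end{equation}

A \emph{forced profile} is a function $\psi=\lambda S+c_0+\psi_\eta+F$, with $\eta\in C(\T)$ and $F\in\CF$, that vanishes on the graph of $\eta$. Distances are measured in the variables $(\eta,\lambda,c_0,F)\in C(\T)\times\R^2\times\CF$. Define
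\[
n_1(u)=\sum_{j=1}^3u\big(\pi+2\pi j,\eta_*(\pi)\big),\qquad n_2(u)=\int_\CC u\,\Delta F_0.
\]
We call $\psi$ \emph{normalized} if $n_1(\psi)=n_2(\psi)=0$. This holds for $\psi_*$. Moreover,
\begin{equation}\label{eq:norm}
n_1(U_*)>0,\qquad n_2(H_*)=-\int F_0\,dw_*\neq0,\qquad n_1(H_*)=n_2(U_*)=0.
\end{equation}

\subsection{Structure near the crests}
The next proof tracks the quadratic part of $\psi$ from scale to scale, following an idea of Andersson, Shahgholian and Weiss \cite{ASW}. Put $L(r)=r\log(1/r)$. Let $q=\psi/(y-\eta)$, extended by $\psi_y$ on $\Gamma$.

\begin{lem}\label{lem:crest}
There are $\rho,\theta_0>0$ such that every forced profile close enough to $\psi_*$ has the following properties. In $B_{2\rho}(p_j)$, it has exactly one critical point $z_0$, and $s_j:=-\psi(z_0)\ge0$. Put $\delta=(s_j/\log(1/s_j))^{1/2}$ and $r(x)=\delta+|x-x_0|$. Then, in $B_{3\rho}(z_0)$,
\begin{align}
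|\nabla\psi(z)|&\asymp|z-z_0|\log\frac1{\delta+|z-z_0|},\label{eq:grad}\\
\eta-y_0\asymp r,\qquad q&\asymp L(r+|y-y_0|)\qquad\text{if }|x-x_0|\le\rho\text{ and }y-y_0\ge-\theta_0r.\label{eq:q}
\end{align}
The functions $\eta$ are uniformly Lipschitz, and $\psi_y>0$ on $\Gamma$ away from these critical points. If $s_j=0$, then $z_0\in\Gamma$, and two $C^1$ arcs of $\Gamma$ meet there at a right angle.
\end{lem}

\begin{proof}
By the expansion below, applied to $\psi_*$, the field $\nabla\psi_*$ has an isolated zero of index $-1$ at $p_j$. So $\psi$ has a critical point $z_0$ close to $p_j$. Take it as the origin, and let $D=\{y>\eta\}$, $\kappa=e^{\nu y_0}$ and $s=-\psi(0)$. In $B_1$ we have $\Delta\psi=\mathrm{const}-\kappa\one_D+O(|z|)$. Define
\[
\Lambda(R)=-\frac\kappa{2\pi}\iint_{D\cap\{R<|z'|<1\}}\frac{dx'dy'}{\bar z'^2}=|\Lambda|e^{2i\varphi}.
\]
Expanding the Cauchy kernel for $|z'|>2|z|$ gives, when $|z|=R$,
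\begin{equation}\label{eq:quad}
\psi_x+i\psi_y=-\Lambda(R)\bar z+O(R),\qquad\psi=-s-\tfrac12\operatorname{Re}\big(\overline{\Lambda(R)}z^2\big)+O(R^2).
\end{equation}
For $\psi_*$, the number $\Lambda(R)$ is real and asymptotic to $\frac1{2\pi}\log(1/R)$. Fix $\rho$ small, and take $\psi$ so close to $\psi_*$ that the two values of $\Lambda(3\rho)$ differ by at most one.

As long as $R\ge R_s:=|s|^{1/2}$ and $|\Lambda|$ is large, \eqref{eq:quad} shows that $\psi$ has four simple zeros on $\partial B_R$. Their arguments are $\varphi+\frac\pi4+O(1/|\Lambda|)$ modulo $\frac\pi2$. The zeros trace four arcs, which divide the annulus into four sectors. Each sector avoids $\Gamma$, so it lies either in $D$ or outside $D$. At $R=3\rho$ only the upper sector lies in $D$. Hence
\[
-R\Lambda'(R)=\frac\kappa{2\pi}\frac\Lambda{|\Lambda|}+O\Big(\frac1{|\Lambda|}\Big).
\]
Thus $|\Lambda|\asymp\log(1/R)$ and $|R\varphi'|\le C/\log^2R$ all the way down to $R_s$.

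Between $R_s$ and $R_s':=R_s/|\Lambda(R_s)|$, the number $\Lambda$ changes by $O(\log|\Lambda(R_s)|)$. In $B_{R_s'}$ the function $\psi$ has no zeros, by \eqref{eq:quad}. So $\Lambda$ is constant for $R\le R_s'$. Altogether, $|\Lambda|\asymp\log(1/(|z|+R_s))$ in $B_{3\rho}$, and
\[
\psi=-s+|\Lambda|\big(\tfrac12(y^2-x^2)+O(\theta|z|^2)\big),\qquad\nabla\psi=|\Lambda|\big((-x,y)+O(\theta|z|)\big),
\]
where $\theta$ can be made as small as we wish by the choice of $\rho$. This proves \eqref{eq:grad} and the uniqueness of $z_0$.

The line $x=0$ meets $\Gamma$, so $s\ge0$. For $|x|\le\rho$, each vertical segment contains one zero of $\psi$ with $y\ge0$ and one with $y\le0$. They coincide only if $s=x=0$. By continuity, $\eta$ is the upper one. For a small $\theta_0$, we have $-\psi\asymp rL(r)$ when $|y|\le\theta_0r$, and $\psi_y\asymp|\nabla\psi|\asymp L(y)$ when $y\ge\theta_0r$. This gives \eqref{eq:q} and the Lipschitz bound. Away from the corners, $\psi_y\ge c$ near $\Gamma_*$. Finally, if $s=0$, then $\varphi$ converges as $R\to0$. By \eqref{eq:quad}, the tangents to the two arcs converge to perpendicular directions.
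\end{proof}

In particular, the forced profiles in a small closed ball about $\psi_*$ form a compact set, on which $s=(s_1,s_2,s_3)$ is continuous.

\subsection{A linear lemma}
The following lemma transfers nondegeneracy to nearby linear problems. It is used four times.

\begin{lem}\label{lem:key}
Let $u_n=G*\sigma_n+\alpha_n+\beta_nS+F^{(n)}$, where $F^{(n)}\in\CF$, each $\sigma_n$ has bounded slices, and $n_1(u_n)=n_2(u_n)=0$. Assume that the $\sigma_n$ are supported in a fixed compact set, and that the following hold.
\begin{enumerate}[(a)]
\item Locally uniformly in $\{d>0\}$, we have $\sigma_{n,x}=u_nV_{n,x}$ for large $n$, where the measure $V_{n,x}\ge0$ has mass tending to $1/W_*(x)$ and support shrinking to $(x,\eta_*(x))$.
\item For each corner $p_j$, there are $z_n\to p_j$ and $0\le\eps_n\to0$ such that
\[
|\sigma_{n,x}|\le\frac C{L(r)}\sup_{B_{Cr}(z_n)}|u_n|\qquad\text{for }|x-x_n|\le\rho/2,\quad r=\eps_n+|x-x_n|.
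\]
\item At each corner, $|u_n(z_n)|\le C\osc_{B_{\eps_n}(z_n)}u_n$. If $\eps_n=0$, this means $u_n(z_n)=0$.
\end{enumerate}
Then $u_n$, $\alpha_n$, $\beta_n$ and $F^{(n)}$ all vanish for large $n$.
\end{lem}

\begin{proof}
Let $Q_n$ be the supremum of $r^{-3/4}\sup_{B_r(z_n)}|u_n|$ over $\eps_n<r\le1$ and over the corners. It is finite by \eqref{eq:kernel}. If the lemma fails, normalize a subsequence so that
\[
Q_n+\sup_{|y|\le Y}|u_n|+|\alpha_n|+|\beta_n|+|F^{(n)}|=1,
\]
where $Y$ is large and fixed. By (b), $|\sigma_{n,x}|\le Cr^{-1/4}/\log(1/r)$ near the corners. Split $\sigma_n$ at $|x-x_n|=r_1$, and use \eqref{eq:kernel} and (c). For $\eps_n<r\le r_1/2$, this gives
\begin{equation}\label{eq:small}
r^{-3/4}\sup_{B_r(z_n)}|u_n|\le Cr^{-3/4}\osc_{B_r(z_n)}u_n\le\frac C{\log(1/r_1)}+C(r_1)r^{1/4}.
\end{equation}
The functions $x\mapsto|\sigma_{n,x}|$ are bounded in $L^2$, so the $u_n$ are locally equicontinuous. Pass to a limit $(u,\alpha,\beta,F)$. On $\Gamma_*$ we have $|u|\le Cd^{3/4}$, and (a) gives $\CL(u,\alpha,\beta)=F$. By \eqref{eq:range}, $F=0$. Nondegeneracy and \eqref{eq:norm} then give $u=0$ and $\alpha=\beta=0$. Now \eqref{eq:small} shows that $Q_n\to0$, which contradicts the normalization.
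\end{proof}

We now check these hypotheses for the difference $u=\psi-\tilde\psi$ of two forced profiles that tend to $\psi_*$. Here $\sigma=e^{\nu y}(\one_{\{y<\tilde\eta\}}-\one_{\{y<\eta\}})$. For $\tau\in[0,1]$, put $z^\tau=(x,(1-\tau)\eta+\tau\tilde\eta)$. Then
\[
u(z^\tau)=(\tilde\eta-\eta)\,\varpi,\qquad\varpi=\tau q(z^\tau)+(1-\tau)\tilde q(z^\tau).
\]
Wherever $\varpi>0$, we therefore have $\sigma_x=uV_x$, with
\begin{equation}\label{eq:V}
\int v\,dV_x=\int_0^1v(z^\tau)\frac{e^{\nu y^\tau}}{\varpi}\,d\tau.
\end{equation}
This gives (a).

Near a corner, use the notation of Lemma \ref{lem:crest} for both profiles. Put $\eps=\delta+\tilde\delta+|z_0-\tilde z_0|$ and $\hat r=\eps+|x-x_0|$. For a small constant $\theta_1>0$, we claim that
\begin{equation}\label{eq:Vbound}
|y_0-\tilde y_0|\le\theta_1\max(r,\tilde r)\quad\Longrightarrow\quad\varpi\asymp L(\hat r)\ \text{ and }\ |z^\tau-z_0|\le C\hat r.
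\end{equation}
By symmetry, assume that $r\ge\tilde r$, so that $r\asymp\hat r$. Then $\tilde\eta\ge\tilde y_0\ge y_0-\theta_0r$ and $\eta\ge\tilde y_0+cr$. So \eqref{eq:q} applies at $z^\tau$ to both profiles. It gives $q\asymp L(r)$ and $c(1-\tau)L(r)\le\tilde q\le CL(r)$, which proves \eqref{eq:Vbound}.

Call the two profiles \emph{separated} at this corner if $|z_0-\tilde z_0|\ge\theta_1\max(\delta,\tilde\delta)$. If they are not separated, then \eqref{eq:Vbound} applies for all $x$, and (b) holds.

If they are separated, then both (b) and (c) hold with center $z_0$. This is clear when $\eps=0$. Otherwise $|z_0-\tilde z_0|\asymp\eps$, and \eqref{eq:grad} gives $|\nabla u(z_0)|\asymp L(\eps)$ and $|u(z_0)|\le C\eps L(\eps)$. Since $\Delta u$ is bounded, the interior gradient estimate yields $\osc_{B_\eps(z_0)}u\ge c\eps L(\eps)$. This proves (c). It also proves (b) for $|x-x_0|\le\eps/\theta_1$, where $|\sigma_x|\le C\eps$. For the other $x$, use \eqref{eq:Vbound}.

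\subsection{Prescribing the saddle values}
\begin{prop}\label{prop:family}
Near $\psi_*$, the only normalized forced profile with $s=0$ is $\psi_*$. Moreover, there are $s_0>0$ and a continuous family $\psi_s$, $s\in(0,s_0)^3$, of normalized forced profiles with saddle values $-s_j$, such that $\psi_s\to\psi_*$ as $s\to0$.
\end{prop}

\begin{proof}
Two forced profiles with $s=0$ are separated at every corner. So the first claim follows from Lemma \ref{lem:key}. Fix a closed ball $\mathcal N$ about $\psi_*$ in which it holds. By compactness, the normalized forced profiles in $\mathcal N$ tend to $\psi_*$ as $s\to0$. Let $\mathcal M$ be the set of those with $s\in(0,s_0)^3$. For small $s_0$, it lies in the interior of $\mathcal N$, and the map $s:\mathcal M\to(0,s_0)^3$ is proper.

This map is a local homeomorphism. Indeed, at a point of $\mathcal M$, the saddles lie off $\Gamma$ and are nondegenerate by \eqref{eq:grad}. So
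\[
(\eta,\lambda,c_0,F)\mapsto\big(\psi(\cdot,\eta),\,s,\,n_1(\psi),\,n_2(\psi)\big)\in C(\T)\times\R^5
\]
is $C^1$ near that point. The derivative of the first component in $\eta$ is $\dot\eta\mapsto\psi_y\dot\eta-\int G(z-z')e^{\nu\eta}\dot\eta\,dx'$. Hence the full derivative is Fredholm of index zero. For an element of its kernel, the function $u=-\dot\psi$ has the form required in Lemma \ref{lem:key}, where $\sigma_x$ is the point mass $ue^{\nu\eta}/\psi_y$ on $\Gamma$. It vanishes at the saddles, and (b) follows from \eqref{eq:q} with $\eps=\delta$. So the kernel is trivial if $s_0$ is small.

Next, $\mathcal M$ is not empty. By Lemma \ref{lem:inv}, the fixed point $\eta_*$ of $\mathbf T$ is isolated and has nonzero index. So $\mathbf T$ has fixed points for all small $\delta>0$, and they tend to $\eta_*$ as $\delta\to0$. By \eqref{eq:along}, we have $\lambda S-\Psi=c_\delta e^{\nu y}$ on their graphs, where $c_\delta\to0$. Subtracting $c_\delta e^{\nu y}=c_\delta(1+\nu S)$ gives even profiles with $\psi_y=U>0$ on $\Gamma$. They therefore have $s_j>0$. A small vertical translation normalizes them.

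Thus $s$ is a covering map of the cube $(0,s_0)^3$. Let $\psi_s$ be one of its sheets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
For $k>2/\nu_0$, take $\nu=-2/k$ in Proposition \ref{prop:nd}. This gives $f_k$, together with (i) and (iii). A V-state as in (ii) gives a $2\pi$-periodic profile close to $\psi_*$, because $\lambda$ and $c_0$ are determined by two points of $\Gamma$ at different heights. By \eqref{eq:norm}, a small translation normalizes it. It has $s=0$ by Lemma \ref{lem:crest}, so it equals $\psi_*$ by Proposition \ref{prop:family}.
\end{proof}

\section{Breaking the Reflection Symmetry}\label{sec:break}

It remains to choose $s$, with three distinct entries, so that the forcing $F_s$ of $\psi_s$ vanishes.

\subsection{Comparison with a mirror image}
Fix $j\in\{1,3\}$, and let $p_i$ and $p_l$ be the other two corners. Apply \eqref{eq:V} to $\psi=\psi_s$ and $\tilde\psi=\psi_s\circ\iota_j$. The mirror image is again a normalized forced profile, and $u=\psi-\tilde\psi$ is odd under $\iota_j$.

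At $p_j$, the two saddles have the same height, so \eqref{eq:Vbound} holds for all $x$. Their midpoint lies on the axis of $\iota_j$, where $u=0$. Taking it as the center, we obtain (b) and (c) there.

At $p_i$ and $p_l$, the profiles are not separated if $s_0$ is small. Otherwise they would be separated at both corners, by symmetry, along a sequence $s\to0$. Lemma \ref{lem:key} would give $u=0$, although the saddles differ.

So \eqref{eq:V} defines an $\iota_j$-invariant positive measure $V=V_x\,dx$, with
\begin{equation}\label{eq:u}
u=G*(uV)+F_s-F_s\circ\iota_j,\qquad|V_x|\asymp1/L(\hat r)\ \text{ near the corners}.
\end{equation}
At $p_i$ and $p_l$ we have $\eps\asymp\delta+\tilde\delta$. Thus $\eps$ tends to zero there exactly when $\max(s_i,s_l)$ does, whatever the value of $s_j$.

Let $\mathcal H_j$ be the space of $\iota_j$-odd functions $v\in H^1(\CC)$ with $n_2(v)=0$, normed by $\|\nabla v\|_{L^2}$. Let $\mu^j_1(s)\ge\mu^j_2(s)\ge\cdots$ be the eigenvalues of the form $\int v^2\,dV$ on $\mathcal H_j$.

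\begin{lem}\label{lem:eig}
This form is compact, and each $\mu_N^j$ is continuous in $s$. For small $s_0$, the following hold.
\begin{enumerate}[(i)]
\item For each $s^+>0$, there is $N$ such that $\mu^j_N(s)<1$ whenever $\max(s_i,s_l)\ge s^+$.
\item For each $N$, there is $s^->0$ such that $\mu_N^j(s)>1$ whenever $\max(s_i,s_l)\le s^-$.
\item If $\mu_N^j(s)=1$ for some $N$, then $F_s-F_s\circ\iota_j\in\R F_0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the inequality $\sup_yv^2\le2\|v(x,\cdot)\|_{L^2}\|v_y(x,\cdot)\|_{L^2}$ and its version on bounded intervals. Together with Rellich's theorem, it shows that measures with uniformly bounded slices and supports give uniformly compact forms. Continuity in $s$ follows from the continuity of $\varpi>0$ and from
\[
\int|v(x,\eta_1(x))-v(x,\eta_2(x))|^2dx\le\|\eta_1-\eta_2\|_{L^\infty}\|v_y\|_{L^2}^2.
\]

(i) The slices of $V$ are uniformly bounded, except for those near $p_j$ with $\hat r\le r_1$. By Hardy's inequality for odd functions, the latter contribute at most
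\[
\frac C{\log(1/r_1)}\int\frac{\sup_yv^2}{|x-2\pi j|}\,dx\le\frac C{\log(1/r_1)}\|\nabla v\|_{L^2}^2.
\]
Choose $r_1$ so that this constant is less than $\frac12$, and apply uniform compactness to the rest.

(ii) Let $z_0$ be the saddle near $p_i$. For large $T$, let $v_T$ be piecewise linear in $\log|z-z_0|$, equal to $1$ for $e^{-2T}\le|z-z_0|\le e^{-T}$, and supported in $e^{-3T}\le|z-z_0|\le e^{-T/2}$. Extend it to be odd under $\iota_j$. Then $v_T\in\mathcal H_j$, since $F_0$ vanishes near the corners. If $\eps\le e^{-3T}$, then
\[
\int|\nabla v_T|^2\le\frac CT,\qquad\int v_T^2\,dV\ge c\int_{e^{-2T}}^{ce^{-T}}\frac{dr}{r\log(1/r)}\ge c.
\]
Take $N$ such functions with large $T$ and disjoint supports, and use the min-max principle.

(iii) An eigenfunction satisfies $-\Delta v=vV+\kappa\Delta F_0$, where $\kappa$ is a Lagrange multiplier. So $v=G*(vV)-\kappa F_0$. The slices of $vV$ have masses in $L^2(dx)$, so $v$ is continuous. Some nontrivial linear combination of $u$ and $v$ vanishes at the saddle $z_0$ near $p_i$. Being odd, it also vanishes at $\iota_jz_0$ and on the axis, and it is annihilated by $n_1$. It is annihilated by $n_2$ as well. By \eqref{eq:u}, it satisfies all the hypotheses of Lemma \ref{lem:key}, with constants independent of $N$. Hence it is zero if $s_0$ is small. So $u$ is a multiple of $v$, and comparison with \eqref{eq:u} proves the claim.
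\end{proof}

\begin{lem}\label{lem:free}
If $\mu^1_{N}(s)=\mu^3_{N'}(s)=1$ for some $N$ and $N'$, then $F_s=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:eig}(iii), the component of $F_s$ in the span of the translates of $F_1$ is fixed by both $\iota_1$ and $\iota_3$. It is therefore zero, and $F_s=\kappa F_0$ for some $\kappa$. For every Lipschitz $\eta$,
\[
\int_\T\psi_\eta(x,\eta)\,dS(\eta)=\big\langle\partial_x\Delta\psi_\eta,\psi_\eta\big\rangle=0.
\]
Here the $x$-average of $\psi_\eta$ does not contribute, and the rest decays as $|y|\to\infty$. Integrating $\psi_s(x,\eta)=0$ against $dS(\eta)$ thus gives $\kappa\int F_0\,dS(\eta)=0$. The last integral is close to $\int F_0\,dw_*\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $m\ge2$ satisfy $3m>2/\nu_0$. Take $k=3m$ and $\nu=-2/k$, so that profiles on $\CC$ are $m$-fold V-states.

Let $s_1^+\in(0,s_0)$ be arbitrary. By Lemma \ref{lem:eig} with $j=3$, there are $N'$ and $s_1^-<s_1^+$ such that
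\[
\mu^3_{N'}<1\ \text{ if }s_1=s_1^+,\qquad\mu^3_{N'}>1\ \text{ if }s_1,s_2\le s_1^-.
\]
Next let $s_2^+\in(0,s_1^-)$ be arbitrary. By the same lemma with $j=1$, there are $N$ and $s_2^-<s_2^+$ such that
\[
\mu^1_N<1\ \text{ if }s_2=s_2^+,\qquad\mu^1_N>1\ \text{ if }s_2,s_3\le s_2^-.
\]
Fix any $s_3\in(0,s_2^-)$. On the rectangle $[s_1^-,s_1^+]\times[s_2^-,s_2^+]$, the continuous functions $\mu^3_{N'}-1$ and $\mu_N^1-1$ change sign between the respective pairs of opposite sides. By the Poincar\'e--Miranda theorem, they have a common zero. By Lemma \ref{lem:free}, the corresponding $\psi_s$ is a profile, with
\[
s_1>s_2>s_3>0.
\]
It has $\psi_y>0$ on $\Gamma$, so it gives a V-state with analytic boundary.

Now let $s_3\to0$. By compactness, we obtain a profile with $(s_1,s_2)$ in the same rectangle and $s_3=0$. By Lemma \ref{lem:crest}, its graph has one right-angle corner per period and is analytic elsewhere. The V-state thus has exactly $m$ corners. Both kinds of V-states tend to $D(f_{3m})$ as $s_1^+\to0$.

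It remains to identify the symmetries. Consider a similarity between two of these patches, possibly equal. It fixes the origin, which is the centroid of both. A noncircular patch determines its angular velocity, so the similarity carries one profile to a positive multiple of the other. In logarithmic coordinates it has the form $(x,y)\mapsto(\pm x+x_1,y+y_1)$. Since both graphs are close to $\Gamma_*$, it is close to a symmetry of $\Gamma_*$. It therefore maps saddles to saddles, and it multiplies all the $s_j$ by a common factor.

Because $s_1>s_2>s_3$ for both patches, the similarity preserves the labels $1,2,3$, and hence their cyclic order. This excludes the minus sign. So no reflection preserves any of our patches. If the two patches coincide, the first saddle is fixed in $\CC$, so $x_1\in6\pi\Z$ and $y_1=0$. The similarity is then a rotation by a multiple of $2\pi/m$.

Finally, the same argument shows that $s_2/s_1$ is a similarity invariant of these patches. It is positive and at most $s_2^+/s_1^-$, which can be made arbitrarily small. So there are infinitely many similarity classes of each kind. \qed

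\end{document}
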